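\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thm2}{Theorem}
\newtheorem{defn2}[thm2]{Definition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newenvironment{prf}[1][Proof]{\noindent\textbf{#1:}\ }{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\smnoind}{\smallskip\noindent}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

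\title{Local spectral gap for arbitrary dense subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Local spectral gap, Invariant states, Banach--Ruziewicz problem, Relative property $(T)$, Orbit equivalence}
\subjclass[2020]{Primary: 22D40, 43A07; Secondary: 22D55, 37A20, 46L55}

\begin{abstract}
Let $G$ be a simple group over a local field of characteristic zero and $H$ a closed non-amenable subgroup. We prove that every countable dense subgroup of $G$ acts on $G/H$ with local spectral gap. No algebraicity or Diophantine condition is needed, and one constant serves for all dense subgroups. All these actions are therefore strongly ergodic, and when they preserve a measure, the Banach--Ruziewicz problem for invariant means on $L^\infty$ has a positive answer. We deduce that for $n\geq 4$, any countable dense subgroup of $\SL_n(\BR)$ is determined up to conjugacy in $\GL_n(\BR)$ by its orbit equivalence relation on $\BR^n$.
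\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is either a non-trivial connected real Lie group (the \emph{real case}), or the group of $k$-points of a connected almost $k$-simple algebraic group over a finite extension $k$ of $\BQ_p$ (the \emph{$p$-adic case}). Its Lie algebra, over $\BR$ or $\BQ_p$, is $\kg$. For a closed subgroup $H$, we give $X=G/H$ a quasi-invariant Radon measure $m$ defined by a rho-function, which we take to be invariant whenever possible. A \emph{window} is a relatively compact Borel subset of $X$ with non-empty interior. Following \cite{BIS}, where $m$ is assumed invariant, we say that a countable subgroup $\Gamma\subseteq G$ acts on $X$ with \emph{local spectral gap} if for every window $B$ there are a finite set $S\subseteq\Gamma$ and $\kappa>0$ such that
\begin{equation}\label{eq:lsg}
\|f\|_B\ \leq\ \kappa\max_{s\in S}\|\lambda_sf-f\|_B
\qquad\Big(f\in L^2_\loc(X),\ \int_Bf\,dm=0\Big).
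\end{equation}
Here $\|\cdot\|_B$ is the norm of $L^2(B,m)$ and $(\lambda_sf)(x)=f(s^{-1}x)$. For compact $X$ and invariant $m$, this is the usual spectral gap for an ergodic action.

The interest of this property comes largely from the Banach--Ruziewicz problem, through the following results.

\begin{thm2}\label{thm:known}
Let $\Gamma$ be a countable dense subgroup of a connected simple real Lie group $G$.

\smnoind
(a) (\cite[Theorem D]{BIS}; cf.\ \cite{Sch}, \cite{Mar}) The translation action of $\Gamma$ on $G$ has local spectral gap if and only if every finite-valued, finitely additive, $\Gamma$-invariant measure on the relatively compact measurable subsets of $G$ is a multiple of the Haar measure.

\smnoind
(b) (\cite{BG}, \cite{BdS}, \cite[Theorem A]{BIS}) These conditions hold if the matrices of $\Ad\Gamma$ have algebraic entries in some basis of $\kg$.
\end{thm2}

Li and Ng \cite{LN} used the standard form to carry the link between spectral gap and invariant states over to actions on von Neumann algebras. The harder part of the subject is to establish the gap. Whether algebraicity can be dropped from part (b) is a long-standing question, which is open even for almost every pair of elements of $\mathrm{SU}(2)$ (see \cite{GJS}, \cite{PS}). The results of \cite{BIS} on homogeneous spaces $G/H$ carry the same hypothesis. We will remove it for all homogeneous spaces of simple groups with non-amenable stabilizers, by studying invariant states on the $C^*$-algebra of an auxiliary nilpotent group.

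\begin{defn2}
(a) A finite dimensional module $V$ of a group $H$, over $\BR$ or $\BQ_p$, is \emph{amenable} if the closure of the image of $H$ in $\GL(V)$ is an amenable locally compact group.

\smnoind
(b) A subgroup $H\subseteq G$ is \emph{totally non-amenable} if the $H$-module $\kg/\ka$ is non-amenable for every ideal $\ka\neq\kg$.
\end{defn2}

Suppose that $G$ is simple with finite center, as it always is in the $p$-adic case. Then $\Ad:G\to\GL(\kg)$ is proper with finite kernel, so a closed subgroup is totally non-amenable exactly when it is non-amenable. Our main result, proved in Section 2, is the following.

\begin{thm2}\label{thm:main}
Let $H$ be a closed totally non-amenable subgroup of $G$.

\smnoind
(a) Every countable dense subgroup of $G$ acts on $G/H$ with local spectral gap.

\smnoind
(b) For each window $B$ there are a compact set $K\subseteq G$, a neighborhood $O$ of $e$ and $\kappa>0$ such that \eqref{eq:lsg} holds with $S=F\cup F^2$ for every finite set $F\subseteq G$ satisfying $K\subseteq FO$.
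\end{thm2}

Thus the gap depends only on how well $F$ fills out a fixed compact set. The theorem applies to linear and symplectic actions, Grassmannians, de Sitter and Minkowski spaces, and two-sided translations (see Example \ref{eg}). It does not settle the question in Theorem \ref{thm:known}(b) itself: our argument gives nothing when $H$ is amenable, in particular for $H=\{e\}$ or for rotations of a sphere. The constants in part (b) are not explicit.

Let us describe the closest results that do not use arithmetic. When $H$ is a lattice, spectral gap can be obtained from the decay of matrix coefficients (see the survey \cite{Bek}). On closed manifolds, DeWitt and Dolgopyat \cite{DD} obtained an essential spectral gap for random volume preserving diffeomorphisms that expand all covectors on average (see also \cite{DDZ}). Our proof is related to theirs, but such expansion is often unavailable under our hypothesis. For instance, $\mathrm{Sp}_{2n}(\BR)$ preserves a nowhere vanishing $1$-form on $\BR^{2n}\setminus\{0\}$. We therefore replace the tangent space by a nilpotent group $N$ of step at most two, and attach to a sequence of oscillating functions a family of states on $C^*(N)$. These states are relatives of the defect measures of \cite{Ger} and \cite{FF}. The density of $\Gamma$ makes them almost $H$-invariant, and relative property $(T)$ then rules them out. The use of relative property $(T)$ in the Banach--Ruziewicz problem goes back to Margulis \cite{Mar}.

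Theorem \ref{thm:main} has two applications. The first, in Section 3, concerns invariant means. Let $L^\infty_c(X)$ be the space of compactly supported elements of $L^\infty(X,m)$, and let $\mu$ be a probability measure equivalent to $m$. Recall that the action of $\Gamma$ is \emph{strongly ergodic} if $\mu(A_n)(1-\mu(A_n))\to0$ whenever $\mu(\gamma A_n\triangle A_n)\to0$ for all $\gamma\in\Gamma$.

\begin{thm2}\label{thm:mean}
Let $H$ be a closed totally non-amenable subgroup of $G$, and let $\Gamma$ be any countable dense subgroup of $G$.

\smnoind
(a) The action of $\Gamma$ on $G/H$ is strongly ergodic.

\smnoind
(b) If $m$ is invariant, then every $\Gamma$-invariant positive linear functional on $L^\infty_c(G/H)$ is a multiple of integration against $m$.
\end{thm2}

The second application, in Section 4, is to rigidity. Two ergodic actions are \emph{stably orbit equivalent} if there is a measure class preserving isomorphism between non-null subsets that identifies the restricted orbit relations. We use the same definition when the second action is not assumed ergodic. Ioana \cite[Theorem F]{Io} classified actions of dense subgroups on homogeneous spaces in this sense, assuming that the translation actions on the ambient groups are strongly ergodic. For lattices and certain special dense subgroups, superrigidity of the linear action was proved in \cite{PV} and \cite{DV}. The next theorem assumes only density.

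\begin{thm2}\label{thm:rigid}
Let $n\geq4$ and $d\geq1$. Let $\Gamma$ be a countable dense subgroup of $\SL_n(\BR)$ and $\Lambda$ any countable subgroup of $\GL_d(\BR)$. The following statements are equivalent.
\begin{enumerate}
\item $d=n$ and $\Lambda=T\Gamma T^{-1}$ for some $T\in\GL_n(\BR)$.
\item The actions $\Gamma\curvearrowright\BR^n$ and $\Lambda\curvearrowright\BR^d$ are stably orbit equivalent.
\end{enumerate}
If $\Gamma$ is word hyperbolic, for example free of finite rank, they are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{2}
\item $L^\infty(\BR^n)\rtimes\Gamma\cong L^\infty(\BR^d)\rtimes\Lambda$.
\end{enumerate}
\end{thm2}

A little more notation is needed. We write $(\rho_gf)(x)=f(xg)$ for functions on $G$, and fix a norm $|\cdot|$ on $\kg$. The symbol $C_c^\infty(G)$ denotes the real valued, compactly supported, smooth functions, where ``smooth'' means locally constant in the $p$-adic case. Such functions also act as multiplication operators. The letter $C$ denotes a constant that may change from line to line.

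\section{Invariant States and Local Spectral Gap (Theorem \ref{thm:main})}

Until the end of the proof of Theorem \ref{thm:compact}, $H$ is a \emph{countable} totally non-amenable subgroup of $G$, regarded as a discrete group. This is harmless, since total non-amenability passes to dense subgroups of $H$.

Submodules, quotients and duals of amenable modules are amenable, because a continuous image of an amenable group has amenable closure. Extensions of amenable modules are amenable too: the image of $H$ lies in a closed group of block triangular matrices, which has an abelian normal subgroup with amenable quotient. Hence there is a smallest submodule $W\subseteq\kg$ such that $\kg/W$ is amenable.

\begin{lem}\label{lem:W}
(a) $W$ has no non-zero amenable quotient.

\smnoind
(b) $W+[W,W]=\kg$, and $G$ is unimodular.

\smnoind
(c) There is no $H$-invariant probability measure on $\BP(W^*)$.
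\end{lem}
\begin{prf}
(a) If $W/W'$ is amenable, then so is $\kg/W'$, and hence $W'=W$.

\smnoind
(b) Put $\ka=W+[W,W]$. The bracket defines an $H$-map
$$W\to\operatorname{Hom}(\kg/W,\kg/\ka).$$
The action on the target extends continuously to the closure of $H$ in $\GL(\kg/W)$, so the target is amenable. By part (a) the map is zero, that is, $[W,\kg]\subseteq\ka$. The Jacobi identity gives $[[W,W],\kg]\subseteq[W,\kg]$. Thus $\ka$ is an ideal, and since $\kg/\ka$ is amenable, $\ka=\kg$.

In the real case, $H$ acts trivially on $\kg/[\kg,\kg]$, so $\kg$ is perfect and $G$ is unimodular. In the $p$-adic case, $G$ is semisimple and hence unimodular.

\smnoind
(c) Suppose that $\nu$ is such a measure. Among the subspaces of $W^*$ of least dimension whose projectivizations have positive mass, only finitely many, say $V_1,\dots,V_q$, have maximal mass. They are permuted by $H$. The restriction of $\nu$ to $\BP(V_i)$ charges no proper subspace, so its stabilizer in $\mathrm{PGL}(V_i)$ is compact by Furstenberg's lemma (\cite[\S3.2]{Zim}). Hence $V_1+\dots+V_q$ is an amenable module for a finite index subgroup of $H$, and therefore for $H$. Its dual contradicts part (a).
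\end{prf}

Choose a linear complement $Z$ of $W$ in $\kg$, and write $x=x_W+x_Z$ accordingly. The \emph{tangent group} $N$ is the set $\kg$ with the product
$$x*y\ =\ x+y+\tfrac12[x_W,y_W]_Z.$$
It is nilpotent, and its abelianization is $W$ by Lemma \ref{lem:W}(b). Since $W$ is $H$-invariant, the formulas
$$h\cdot x=\Ad_hx_W+(\Ad_hx_Z)_Z\qquad\text{and}\qquad\delta_tx=tx_W+t^2x_Z\quad(t\neq0)$$
define an action of $H$ and a group of dilations. Both act by automorphisms of $N$, and they commute. Let $\alpha$ be the induced action of $H$ on $C^*(N)$.

In the next proof, almost invariant states are turned into almost invariant vectors as in \cite[Theorem 2.2]{LN}.

\begin{prop}\label{prop:states}
Let $\psi_j$ be states on $C^*(N)$ with $\|\psi_j\circ\alpha_h-\psi_j\|\to0$ for all $h\in H$. Then the GNS representation of some $\psi_j$ has a non-zero $N$-invariant vector.
\end{prop}
\begin{prf}
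Burger's criterion \cite[Proposition 7]{Bur} says that $(H\ltimes W,W)$ has relative property $(T)$ if $\BP(W^*)$ carries no $H$-invariant probability measure. By \cite[Theorem 1.2]{CMS}, if $N$ is a closed nilpotent normal subgroup of a second countable locally compact group $L$ and $N'=\overline{[N,N]}$, then relative property $(T)$ for $(L/N',N/N')$ implies it for $(L,N)$. Therefore $(H\ltimes N,N)$ has relative property $(T)$.

After composing each $\psi_j$ with a sufficiently small dilation, we may assume that the positive definite functions $\psi_j(x)$ tend to $1$ uniformly on compact subsets of $N$. Let $\sigma_j$ be the GNS representation of $\psi_j$, and put
$$\sigma=\bigoplus_{j,\,h\in H}\sigma_j\circ\alpha_h\qquad\text{and}\qquad M=\sigma(N)''.$$
Then $\alpha$ extends to $M$, and the $\psi_j$ extend to normal states. By Kaplansky's density theorem, these are still almost invariant in norm.

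Represent $M$ in standard form. Let $U_h$ be the canonical implementation of $\alpha_h$, and let $\xi_j$ be the vector in the self-dual cone that represents $\psi_j$. By \cite[Lemma 2.10 and Theorem 3.2]{Haa},
$$\|U_h\xi_j-\xi_j\|^2\leq\|\psi_j\circ\alpha_h^{-1}-\psi_j\|\to0.$$
Thus the $\xi_j$ are almost invariant under $H\ltimes N$, and the standard Hilbert space contains a non-zero $N$-invariant vector. This representation of $N$ is quasi-equivalent to $\sigma$, so $\sigma$, and hence some $\sigma_j$, has such a vector.
\end{prf}

We now compare $N$ with small neighborhoods of $e$ in $G$. Put $g_t(x)=\exp(\delta_tx)$. In the $p$-adic case we fix a compact open domain for $\exp$, and set $g_t(x)=e$ when $\delta_tx$ is outside it. As $t\to0$, the Baker--Campbell--Hausdorff formula gives, uniformly for $x,y$ in compact sets and for each $h\in H$,
\begin{equation}\label{eq:BCH}
g_t(x)g_t(y)=g_t\big(x*y+O(t)\big),\qquad hg_t(x)h^{-1}=g_t\big(h\cdot x+O(t)\big).
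\end{equation}
Indeed, the logarithms of the left hand sides differ from $\delta_t(x*y)$ and $\delta_t(h\cdot x)$ by terms $t^2w+O(t^3)$, with $w\in W$ bounded. We also have $g_t(x)^{-1}=g_t(-x)$ for small $t$.

For $s\in\BR$, set $t(s)=e^{-s/2}$ in the real case and $t(s)=p^{\lfloor s\rfloor}$ in the $p$-adic case. For $u\in L^2(G)$ and $r>0$, define
$$\Omega^s_r(u)\ =\ \sup_{|x|\leq r}\|\rho_{g_{t(s)}(x)}u-u\|.$$
The operator in the following lemma measures the scale at which a function oscillates.

\begin{lem}\label{lem:D}
There is a self-adjoint operator $D\geq0$ on $L^2(G)$ that commutes with left translations and has the following properties.

\smnoind
(a) If $U=\rho_h$ with $h\in H$, or if $U\in C^\infty_c(G)$, then $\|[U,e^{i\tau D}]\|\leq C_U|\tau|$ for all $\tau\in\BR$.

\smnoind
(b) $1_{[0,s]}(D)1_K$ is a compact operator for every $s\geq0$ and every compact $K\subseteq G$.

\smnoind
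(c) For each $R>0$ there are $C_R,r_R>0$ such that, for all large $s$ and all $u$ in the range of $1_{[s-R,s+R]}(D)$,
\begin{align}
\Omega_r^s(u)&\leq C_R\,r^{1/2}\|u\|&&(0<r\leq1),\label{eq:upper}\\
|\langle u,v\rangle|&\leq C_R\|u\|\,\Omega^s_{r_R}(v)&&(v\in L^2(G)).\label{eq:lower}
\end{align}
\end{lem}
\begin{prf}
A function $\phi\in C_c^\infty(G)$ with $\|\phi\|_\infty<1$ is the average of the unitaries $\phi\pm i\sqrt{1-\phi^2}$. So in part (a) we may assume that $U$ is either $\rho_h$, or a smooth function of modulus one that is constant outside a compact set. It then suffices to find bounded real functions $D_T$ of $D$, converging pointwise to $D$ in the functional calculus, with
\begin{equation}\label{eq:trunc}
\sup_T\|U^*D_TU-D_T\|<\infty.
\end{equation}
Indeed, $\|e^{i\tau a}-e^{i\tau b}\|\leq|\tau|\|a-b\|$ for bounded self-adjoint $a,b$, and $e^{i\tau D_T}\to e^{i\tau D}$ strongly.

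\smnoind
\emph{The real case.} For $w\in W$, let $X_w$ be the generator of $\tau\mapsto\rho_{\exp\tau w}$. Its domain consists of those $u$ whose distributional derivative along $w$ lies in $L^2(G)$. Fix a basis $(w_i)$ of $W$, and let $\nabla=(X_{w_i})_i$ on $\CD=\bigcap_i\operatorname{dom}X_{w_i}$. This operator is closed and densely defined, and $\|X_wu\|\leq C|w|\|\nabla u\|$ for $w\in W$ and $u\in\CD$. Put
$$\Delta=\nabla^*\nabla,\qquad A=1+\Delta,\qquad D=\log A.$$
These operators commute with left translations.

Each unitary $U$ as above preserves $\CD$ and changes the form $\|u\|^2+\|\nabla u\|^2$ by at most a factor $c\geq1$. For $\rho_h$, this holds because $\Ad_hW=W$. So $A'=U^*AU$ satisfies $c^{-1}A\leq A'\leq cA$ as forms, and in particular $(A'+r)^{-1}\geq(cA+r)^{-1}$ for $r\geq0$. With $D_T=\int_0^T\big((1+r)^{-1}-(A+r)^{-1}\big)dr$, we obtain
$$U^*D_TU-D_T\ \leq\ \int_0^T\big((A+r)^{-1}-(cA+r)^{-1}\big)\,dr\ \leq\ \log c.$$
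Exchanging $A$ and $A'$ gives \eqref{eq:trunc}, and hence part (a).

Next, we claim that for small $y\in\kg$,
\begin{equation}\label{eq:box}
\|\rho_{\exp y}u-u\|\leq C\big(|y_W|+|y_Z|^{1/2}\big)\|\nabla u\|\qquad(u\in\CD).
\end{equation}
This is the ball-box estimate in step two. It is clear for $y\in W$. By Lemma \ref{lem:W}(b), there are $a_j,b_j\in W$ whose brackets $[a_j,b_j]$ form a basis of $\kg$ modulo $W$. For $\tau\geq0$, let $c_j(\tau)$ be the group commutator of $\exp(\sqrt\tau a_j)$ and $\exp(\sqrt\tau b_j)$, and put $c_j(-\tau)=c_j(\tau)^{-1}$. Then $c_j$ is $C^1$ and $c_j'(0)=[a_j,b_j]$. Apply the inverse function theorem to $(w,(\tau_j))\mapsto\exp(w)\prod_jc_j(\tau_j)$. It shows that for small $y'$, the element $\exp y'$ is a product of boundedly many elements $\exp w$ with $w\in W$ and $|w|\leq C|y'|^{1/2}$. Since $\exp y=\exp(y_W)\exp(y')$ with $|y'|\leq C|y_Z|$, the claim follows.

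Let $P=1_{[0,s]}(D)$. As $\nabla P$ is bounded, \eqref{eq:box} gives $\|\rho_gP-P\|\to0$ when $g\to e$. Hence $P$ is a norm limit of operators $P\rho(a)^*$ with $a\in C_c(G)$. Each $\rho(a)^*1_K$ is Hilbert--Schmidt, which proves part (b).

Let $u$ be as in part (c), and write $t=t(s)$. Then $t\|\nabla u\|\leq e^{R/2}\|u\|$, so \eqref{eq:box} implies \eqref{eq:upper}. If $s>R+1$, then $\Delta\geq e^{s-R}/2$ on the spectral subspace containing $u$. Hence
\begin{equation}\label{eq:dual}
|\langle u,v\rangle|=|\langle\nabla\Delta^{-1}u,\nabla v\rangle|\leq\sqrt{2e^R}\,\|u\|\,t\|\nabla v\|\qquad(v\in\CD).
\end{equation}
For general $v\in L^2(G)$, fix a smooth probability density $b$ on $\kg$ supported in the open unit ball, and put $v_t=\int b(x)\rho_{g_t(x)}v\,dx$. Clearly $\|v-v_t\|\leq\Omega_1^s(v)$. Given $w\in W$, let $V$ be the right invariant vector field with value $w$ at $e$, written in exponential coordinates. In the chart $g_t$, left multiplication by $\exp(\tau tw)$ is the flow of
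$$Y_t(x)=V(\delta_tx)_W+t^{-1}V(\delta_tx)_Z.$$
Because $V(0)_Z=0$, the fields $Y_t$ are bounded in $C^1$ on the unit ball as $t\to0$. Changing variables and differentiating at $\tau=0$, we find that $v_t\in\CD$ and
$$tX_wv_t=-\int\operatorname{div}(bY_t)(x)\,\rho_{g_t(x)}v\,dx.$$
The divergence has integral zero, so $t\|\nabla v_t\|\leq C\Omega^s_1(v)$. Now \eqref{eq:dual}, applied to $v_t$, gives \eqref{eq:lower} with $r_R=1$.

\smnoind
\emph{The $p$-adic case.} Choose $\mathbb Z_p$-lattices $W_0\subseteq W$ and $Z_0\subseteq Z$ with $\frac12[W_0,W_0]_Z\subseteq Z_0$, and put $N_0=W_0\oplus Z_0$. By \eqref{eq:BCH}, there is $j_0\geq0$ such that $K_j=g_{p^j}(N_0)$ is a compact open subgroup of $G$ for all $j\geq j_0$. These subgroups decrease to $\{e\}$. Let $P_j$ be the projection onto the right $K_j$-invariant functions for $j\geq j_0$, and let $P_j=0$ for $j<j_0$. Put
$$D=\sum_{j\geq0}(1-P_j)\qquad\text{and}\qquad D_T=\sum_{0\leq j<T}(1-P_j).$$
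Then $1_{[0,j]}(D)=P_j$, and $P_j1_K$ has finite rank. This is part (b).

For each unitary $U$ as above, there is an integer $c$ such that $P_{j-c}\leq U^*P_jU\leq P_{j+c}$ for all large $j$. For $\rho_h$ this follows from \eqref{eq:BCH}, while a multiplication operator of the given type commutes with $P_j$ for large $j$. After enlarging $c$, the inequalities hold for all $j$. Summing them gives $\|U^*D_TU-D_T\|\leq c$, which proves part (a).

In part (c), take $j=\lfloor s\rfloor$ and an integer $c\geq R+1$. Then $P_{j+c}u=u$ and $P_{j-c}u=0$. The first equality gives $\Omega_r^s(u)=0$ as soon as the ball of radius $r$ lies in $\delta_{p^c}N_0$, and \eqref{eq:upper} follows. The second gives $|\langle u,v\rangle|\leq\|u\|\|v-P_{j-c}v\|$. This implies \eqref{eq:lower} for any $r_R$ such that the ball of radius $r_R$ contains $\delta_{p^{-c}}N_0$.
\end{prf}

Theorem \ref{thm:main} will follow from the next compactness theorem, in which right invariance is only required asymptotically.

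\begin{thm}\label{thm:compact}
Let $(f_n)$ be a sequence in $L^2_\loc(G)$ that is bounded in $L^2$ on some non-empty open set. Suppose that:
\begin{enumerate}[({I}1)]
\item for each $g\in G$ there is a sequence $g_n\to g$ with $\lambda_{g_n}f_n-f_n\to0$ in $L^2_\loc(G)$;
\item $\rho_hf_n-f_n\to0$ in $L^2_\loc(G)$ for each $h\in H$.
\end{enumerate}
Then a subsequence of $(f_n)$ converges in $L^2_\loc(G)$ to a constant.
\end{thm}
\begin{prf}
\emph{Step 1: normalization.} By (I1), the sequence is bounded in $L^2$ near every point. Pass to a subsequence that converges weakly in $L^2_\loc(G)$. By (I1) the limit is left invariant, hence constant, and we subtract it. Along a further subsequence, the measures $|f_n|^2dx$ converge vaguely. Their limit is left invariant as well, so it equals $c\,dx$ for some $c\geq0$. We must show that $c=0$. Suppose not, and rescale so that $c=1$. Then
\begin{equation}\label{eq:norm}
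\phi f_n\to0\text{ weakly}\qquad\text{and}\qquad\|\phi f_n\|\to\|\phi\|_2\qquad(\phi\in C_c^\infty(G)).
\end{equation}

\smnoind
\emph{Step 2: a representation of $N$.} Let $\CL=L^2(\BR;L^2(G))$, on which operators on $L^2(G)$ act fiberwise. For $x\in N$, define a unitary $\pi_x$ on $\CL$ by
$$(\pi_x\eta)(s)=\rho_{g_{t(s)}(x)}\eta(s).$$
Let $\CL^\omega$ be the ultrapower of $\CL$ along a free ultrafilter $\omega$. For $\eta=(\eta_n)\in\CL^\omega$, put
$$q_r(\eta)=\lim_\omega\Big(\int\Omega^s_r(\eta_n(s))^2\,ds\Big)^{1/2}.$$
This is a seminorm with $q_r(\eta)\leq2\|\eta\|$. Therefore
$$\CK=\big\{\eta\in\CL^\omega:\ 1_{(-\infty,s_0]}\eta=0\text{ for all }s_0\in\BR,\text{ and }\lim_{r\to0}q_r(\eta)=0\big\}$$
is a closed subspace. In estimates for vectors of $\CK$, only arbitrarily large $s$ matter, so the errors $O(t)$ in \eqref{eq:BCH} may be taken smaller than any given $r$. Thus, for $\eta\in\CK$, $x,y\in N$, $h\in H$ and $0<r\leq1$, formula \eqref{eq:BCH} yields
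\begin{gather*}
q_r(\pi_x\eta)\leq q_{C_xr}(\eta),\qquad q_r(\rho_h\eta)\leq q_{C_hr}(\eta),\\
\|\pi_x\pi_y\eta-\pi_{x*y}\eta\|\leq q_r(\eta),\qquad\|\rho_h\pi_x\rho_h^{-1}\eta-\pi_{h\cdot x}\eta\|\leq q_r(\eta).
\end{gather*}
Also, $\|\pi_x\eta-\eta\|\leq q_r(\eta)$ when $|x|\leq r$. Letting $r\to0$, we conclude that $\pi$ is a continuous unitary representation of $N$ on $\CK$, that $\rho_h\CK=\CK$, and that $\rho_h\pi_x\rho_h^{-1}=\pi_{h\cdot x}$ on $\CK$.

Each $\phi\in C_c^\infty(G)$ is uniformly continuous, so it preserves $\CK$ and commutes with $\pi$ there. The same is true of the unitary $(\lambda_{g_n})_n$, for any sequence $(g_n)$ in $G$.

We will also need that
\begin{equation}\label{eq:inv}
q_r(\xi)=0\qquad(r>0;\ \xi\in\CK\text{ invariant under }\pi).
\end{equation}
To see this, fix $r'>0$. By compactness and \eqref{eq:BCH}, there are $x_1,\dots,x_l\in N$ such that, for small $t$, each $g_t(x)$ with $|x|\leq r$ equals $g_t(x_i)g_t(y)$ for some $i$ and some $|y|\leq r'$. Hence $q_r(\xi)\leq\sum_i\|\pi_{x_i}\xi-\xi\|+q_{r'}(\xi)=q_{r'}(\xi)$. Now let $r'\to0$.

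\smnoind
\emph{Step 3: the states.} Given $0<\varepsilon<1$, choose a real function $\chi\in C_c^\infty(\BR)$ with $\|\chi\|_2=1$ and $\|\chi'\|_2\leq\varepsilon$. Let $[-R,R]$ contain its support. Define an isometry
$$J:L^2(G)\to\CL,\qquad(Ju)(s)=\chi(D-s)u.$$
It commutes with left translations. The Fourier transform of $Ju$ in the variable $s$ is $\tau\mapsto\hat\chi(-\tau)e^{-i\tau D}u$. So Plancherel's theorem gives, for $U$ as in Lemma \ref{lem:D}(a),
\begin{equation}\label{eq:comm}
\|UJ-JU\|\leq C_U\,\varepsilon,
\end{equation}
where $C_U$ does not depend on $\varepsilon$.

For $\phi\in C_c^\infty(G)$, let $\eta_\phi=(J(\phi f_n))_n\in\CL^\omega$. By \eqref{eq:norm}, $\|\eta_\phi\|=\|\phi\|_2$. By \eqref{eq:norm} and Lemma \ref{lem:D}(b), for each $s_0\geq0$,
$$\|1_{(-\infty,s_0]}J(\phi f_n)\|\leq\|1_{[0,s_0+R]}(D)(\phi f_n)\|\to0.$$
Together with \eqref{eq:upper}, this shows that $\eta_\phi\in\CK$. Integrating \eqref{eq:lower} over $s$, we get $|\langle\eta_\phi,\xi\rangle|\leq C_R\|\eta_\phi\|\,q_{r_R}(\xi)$ for $\xi\in\CK$. By \eqref{eq:inv}, $\eta_\phi$ is therefore orthogonal to all invariant vectors. Consequently, the GNS representation of the positive functional
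$$\psi^\varepsilon_\phi(a)=\langle\pi(a)\eta_\phi,\eta_\phi\rangle\qquad(a\in C^*(N))$$
has no non-zero invariant vector.

If $g_n\to g$ is as in (I1), then $(\lambda_{g_n})_n$ carries $\eta_\phi$ to $\eta_{\lambda_g\phi}$. By (I2) and \eqref{eq:comm}, we also have $\|\rho_h\eta_\phi-\eta_{\rho_h\phi}\|\leq C_h\varepsilon\|\phi\|_2$. Hence, for $g\in G$ and $h\in H$,
\begin{equation}\label{eq:equiv}
\psi^\varepsilon_{\lambda_g\phi}=\psi^\varepsilon_\phi\qquad\text{and}\qquad\lim_{\varepsilon\to0}\|\psi^\varepsilon_\phi\circ\alpha_h^{-1}-\psi^\varepsilon_{\rho_h\phi}\|=0.
\end{equation}

\smnoind
\emph{Step 4: the states are almost invariant.} Let $\phi_0,\phi_1,\dots,\phi_l\in C_c^\infty(G)$, where $\phi_0=1$ on the supports of the other functions. By \eqref{eq:comm}, $\|\eta_{\phi_i}-\phi_i\eta_{\phi_0}\|=O(\varepsilon)$ for $i\geq1$. Since $\phi_i$ commutes with $\pi$, for all real $a_1,\dots,a_l$ we obtain
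\begin{equation}\label{eq:linear}
\limsup_{\varepsilon\to0}\Big\|\sum_{i=1}^la_i\psi^\varepsilon_{\phi_i}\Big\|\ \leq\ \Big\|\sum_{i=1}^la_i\phi_i^2\Big\|_\infty\|\phi_0\|_2^2.
\end{equation}

Fix $\phi\in C_c^\infty(G)$ with $\|\phi\|_2=1$, and let $h\in H$. As $G$ is unimodular, the function $u=\phi^2-(\rho_h\phi)^2$ has integral zero. Choose $\phi_0$ equal to $1$ on a neighborhood of the supports of $\phi$ and $\rho_h\phi$. Given $\delta>0$, take $\beta\in C_c^\infty(G)$ with $\|\beta\|_2=1$ and with support so close to $e$ that $\int u(g)(\lambda_g\beta)^2dg$ is uniformly within $\delta$ of $u$. We may also require that $\phi_0=1$ on the support of $\lambda_g\beta$ for all $g\in\operatorname{supp}u$. A fine partition of $\operatorname{supp}u$ then yields points $z_i\in\operatorname{supp}u$ and numbers $a_i$, the integrals of $u$ over the pieces, with
$$\sum_ia_i=0\qquad\text{and}\qquad\Big\|u-\sum_ia_i(\lambda_{z_i}\beta)^2\Big\|_\infty\leq2\delta.$$
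By \eqref{eq:equiv}, $\sum_ia_i\psi^\varepsilon_{\lambda_{z_i}\beta}=0$. So \eqref{eq:linear} gives
$$\limsup_{\varepsilon\to0}\|\psi_\phi^\varepsilon-\psi^\varepsilon_{\rho_h\phi}\|\leq2\delta\|\phi_0\|_2^2.$$
Since $\delta$ is arbitrary, \eqref{eq:equiv} shows that $\|\psi^\varepsilon_\phi\circ\alpha_h-\psi^\varepsilon_\phi\|\to0$ as $\varepsilon\to0$, for every $h\in H$. The states $\psi_\phi^{1/j}$ now contradict Proposition \ref{prop:states}.
\end{prf}

\begin{prf}[Proof of Theorem \ref{thm:main}]
A dense subgroup contains a finite set $F$ with $K\subseteq FO$, so it suffices to prove part (b). Suppose that it fails for a window $B$. Let $K$ exhaust $G$, let $O$ shrink to $e$, and let $\kappa$ tend to infinity. We obtain finite sets $F_n$ such that every $g\in G$ is a limit of elements $g_n\in F_n$, and functions $f_n\in L^2_\loc(X)$ with
$$\|f_n\|_B=1,\qquad\int_Bf_n\,dm=0,\qquad\max_{s\in F_n\cup F_n^2}\|\lambda_sf_n-f_n\|_B\to0.$$
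Let $B_0$ be a non-empty open set whose closure lies in the interior of $B$. If $g_n\to g$ and $a_n\to a$ with $g_n,a_n\in F_n$, then $\|\lambda_{a_n}(\lambda_{g_n}f_n-f_n)\|_B\to0$. The Radon--Nikodym cocycle of $m$ is continuous, and $a^{-1}B_0\subseteq a_n^{-1}B$ for large $n$. Hence $\|\lambda_{g_n}f_n-f_n\|_{a^{-1}B_0}\to0$. The sets $a^{-1}B_0$ cover $X$, so $\lambda_{g_n}f_n-f_n\to0$ in $L^2_\loc(X)$.

Lifting functions is a topological embedding of $L^2_\loc(X)$ into $L^2_\loc(G)$. The lifts of the $f_n$ satisfy the hypotheses of Theorem \ref{thm:compact} for any countable dense subgroup of $H$. So a subsequence of $(f_n)$ converges in $L^2(B)$ to a constant of norm one and integral zero, which is impossible.
\end{prf}

\section{Invariant Means and Strong Ergodicity (Theorem \ref{thm:mean})}

Part (b) below is the classical convexity argument, in the local form used in \cite{Mar} and \cite{BIS}.

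\medskip

\begin{prf}[Proof of Theorem \ref{thm:mean}]
(a) Let $(A_n)$ be asymptotically invariant, and let $B$ be a window. Applying \eqref{eq:lsg} to $1_{A_n}-m(A_n\cap B)/m(B)$, we get $m(A_n\cap B)\,m(B\setminus A_n)\to0$. Since $\mu(B)$ can be taken arbitrarily close to $1$, it follows that $\mu(A_n)(1-\mu(A_n))\to0$.

\smnoind
(b) Let $\Phi$ be an invariant positive functional. Fix a window $B$, choose $S\subseteq\Gamma$ as in \eqref{eq:lsg}, and put $B'=B\cup\bigcup_{s\in S}s^{-1}B$. The restriction of $\Phi$ to $L^\infty(B')$ is the weak-$^*$-limit of a bounded net $(p_i)$ in $L^1(B')_+$. We extend each $p_i$ by zero. By invariance, $(\lambda_sp_i-p_i)|_B\to0$ weakly in $L^1(B)$ for each $s\in S$. After passing to convex combinations, we may assume that this convergence holds in norm. Then
$$\|\lambda_s\sqrt{p_i}-\sqrt{p_i}\|_B^2\leq\|\lambda_sp_i-p_i\|_{L^1(B)}\to0\qquad(s\in S).$$
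By \eqref{eq:lsg}, there are constants $c_i$ with $\|\sqrt{p_i}-c_i\|_B\to0$. Hence $\Phi$ is a multiple of $m$ on $L^\infty(B)$. Any two windows lie in a third, so the multiple does not depend on $B$.
\end{prf}

\begin{eg}\label{eg}
Theorems \ref{thm:main} and \ref{thm:mean} apply to all countable dense subgroups in each of the following situations. Here $k$ is any local field of characteristic zero.

\smnoind
(a) $\SL_n(k)$, with $n\geq3$, acting on any Grassmannian of $k^n$, or on the linearly independent $j$-tuples in $k^n$ for $1\leq j\leq n-2$. In each case the stabilizer contains a closed copy of $\SL_2(k)$. The same is true of $\mathrm{Sp}_{2n}(k)$ acting on $k^{2n}\setminus\{0\}$, for $n\geq2$.

\smnoind
(b) $\mathrm{SO}_0(n,1)$ acting on the de Sitter space $\mathrm{SO}_0(n,1)/\mathrm{SO}_0(n-1,1)$, for $n\geq3$.

\smnoind
(c) The Poincar\'e group $\mathrm{SO}_0(n,1)\ltimes\BR^{n+1}$ acting on Minkowski space, for $n\geq2$. The only proper ideals are $0$ and $\BR^{n+1}$, so the Lorentz group is totally non-amenable.

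\smnoind
(d) $L\times L$ acting on $L$ by two-sided translations, where $L$ is a connected non-compact simple real Lie group with finite center. The diagonal is totally non-amenable. In particular, $\Gamma_1\times\Gamma_2$ acts on $L$ with local spectral gap for any two countable dense subgroups $\Gamma_1,\Gamma_2\subseteq L$.
\end{eg}

\section{Strong Ergodicity and Orbit Equivalence (Theorem \ref{thm:rigid})}

As in \cite{Io}, we deform an orbit equivalence and apply strong ergodicity to an invariant of the deformed maps. Our invariant is the space of linear relations between values at nearby points of a line. To exploit it we need a lemma, whose proof is the self-correction argument from polynomial testing (\cite{RS}, \cite{AKKLR}).

\begin{lem}\label{lem:poly}
Let $\theta,\theta_1,\dots,\theta_l:\BR^n\to\BR^d$ be Borel maps, where $l\geq1$, and let $b_1,\dots,b_l$ be non-zero real numbers. If
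$$E=\Big\{(x,y):\ \theta(x)+\sum_{i=1}^l\theta_i(x+b_iy)=0\Big\}$$
is non-null, then $\theta$ agrees with a polynomial map on a non-null set.
\end{lem}
\begin{prf}
For $h=(h_1,\dots,h_l)\in(\BR^n)^l$ and $I\subseteq\{1,\dots,l\}$, put $h_I=\sum_{i\in I}h_i$ and
$$\partial_h\theta(x)=\sum_I(-1)^{|I|}\theta(x+h_I).$$
If the $2^l$ points $\big(x+h_I,\ y-\sum_{i\in I}h_i/b_i\big)$ all lie in $E$, then $\partial_h\theta(x)=0$, because each $\theta_i$ cancels in the alternating sum. Translating the arguments, we may assume that $(0,0)$ is a density point of $E$. Let $B_r$ be the open ball of radius $r$ about $0$, and fix a small $\varepsilon>0$. After rescaling, $\partial_h\theta(x)=0$ for all $(x,h)\in B_{2l+2}^{\,l+1}$ outside a set of measure less than $\varepsilon$. Below, $C$ and all bounds on densities depend only on $n$ and $l$.

Put
$$Q(x,h)=\theta(x)-\partial_h\theta(x)=-\sum_{I\neq\emptyset}(-1)^{|I|}\theta(x+h_I).$$
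Fix any $x\in B_{l+1}$, and let $h,h'$ be independent and uniform in $B_1^l$. Replacing $h_1$ by $h_1'$ changes $Q(x,h)$ by $\pm\partial_{(h_1'-h_1,h_2,\dots,h_l)}\theta(x+h_1)$. The arguments of this difference have a bounded joint density, so it vanishes with probability at least $1-C\varepsilon$. Changing the coordinates one at a time, we see that $Q(x,h)=Q(x,h')$ with probability at least $1-C\varepsilon$. So $Q(x,h)$ takes a single value $P(x)$ with probability at least $1-C\varepsilon$.

The map $P$ is measurable on $B_{l+1}$. By Fubini's theorem, it agrees with $\theta$ on a non-null subset of $B_1$. It is also bounded: if $\{|\theta|>M\}\cap B_{2l+2}$ has measure less than $\varepsilon$, then $|P|\leq2^lM$.

Now fix $x\in B_1$ and $k\in B_1^l$. Let $h_i,r_{ij}$ $(1\leq i,j\leq l)$ be independent and uniform in $B_{1/(l+1)}$. For $J\subseteq\{1,\dots,l\}$, put $h^J_i=h_i+\sum_{j\in J}r_{ij}$. Each $h^J$ has a bounded density on $B_1^l$. Hence, with probability at least $1-C\varepsilon$,
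$$\partial_kP(x)=\sum_J(-1)^{|J|}Q(x+k_J,h^J)=-\sum_{I\neq\emptyset}(-1)^{|I|}\,\partial_{k(I)}\theta(x+h_I),$$
where $k(I)_j=k_j+\sum_{i\in I}r_{ij}$. For $I\neq\emptyset$, the pair $(x+h_I,k(I))$ has a bounded density. So the right hand side vanishes with probability at least $1-C\varepsilon$. If $\varepsilon$ was chosen small enough, it follows that $\partial_kP(x)=0$ for all such $x$ and $k$. Thus all distributional derivatives of $P$ of order $l$ vanish on $B_1$, and $P$ agrees almost everywhere there with a polynomial.
\end{prf}

\begin{prf}[Proof of Theorem \ref{thm:rigid}]
Clearly (1) implies (2) and (3).

\smnoind
$(2)\Rightarrow(1)$. Let $\theta$ be a stable orbit equivalence, defined on $A\subseteq\BR^n$. Since $\Gamma$ acts ergodically, we can extend it by $\theta(x)=\theta(\gamma_xx)$, where $\gamma_x\in\Gamma$ is chosen measurably with $\gamma_xx\in A$. Preimages of null sets under $\theta$ are null. For $x,x'$ in a $\Gamma$-invariant conull set, we have
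\begin{equation}\label{eq:OE}
x'\in\Gamma x\quad\Longleftrightarrow\quad\theta(x')\in\Lambda\theta(x).
\end{equation}
For $\gamma\in\Gamma$, choose a measurable map $c_\gamma:\BR^n\to\Lambda$ with $\theta(\gamma x)=c_\gamma(x)\theta(x)$ almost everywhere.

For $t>0$ and $(x,y)\in\BR^n\times\BR^n$, consider the non-zero subspace
$$V_t(x,y)=\Big\{a\in\BR^{d+1}:\ \sum_{i=0}^da_i\,\theta(x+ity)=0\Big\}.$$
Give $\BR^n\times\BR^n$ the Gaussian probability measure. For fixed $\gamma$, the probability that $c_\gamma(x+ity)=c_\gamma(x)$ for all $i\leq d$ tends to $1$ as $t\to0$. On this event, $V_t(\gamma x,\gamma y)=V_t(x,y)$ almost surely.

As $n\geq4$, the diagonal action of $\Gamma$ on $\BR^n\times\BR^n$ is strongly ergodic, by Theorem \ref{thm:mean}(a) and Example \ref{eg}(a). Hence the law of $V_t$ has an atom for some $t>0$. Otherwise, taking preimages under $V_{1/j}$ of sets of probability $1/2$ would give a non-trivial asymptotically invariant sequence. So there is $a\neq0$ with $\sum_ia_i\theta(x+ity)=0$ on a non-null set. Choose $j$ with $a_j\neq0$, and take $x+jty$ as the new first variable. By Lemma \ref{lem:poly}, $\theta$ agrees with a polynomial map $P$ on a non-null set $A_0$.

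The set $P(\BR^n)$ is non-null, because its preimage under $\theta$ contains $A_0$. Therefore $d\leq n$, and $1,P_1,\dots,P_d$ are linearly independent. If $\gamma\in\Gamma$ is close to $e$, then $A_0\cap\gamma^{-1}A_0$ is non-null. So for some $\ell\in\Lambda$, the polynomial identity
\begin{equation}\label{eq:P}
P(\gamma x)=\ell P(x)
\end{equation}
holds on a non-null set, and hence everywhere. A dense subgroup of a connected group is generated by its intersection with any neighborhood of $e$. Thus every $\gamma\in\Gamma$ satisfies \eqref{eq:P} for some $\ell\in\Lambda$.

It follows that the span of $P_1,\dots,P_d$ is invariant under $\Gamma$, and by density under $\SL_n(\BR)$. The spaces of homogeneous polynomials are irreducible and pairwise inequivalent under $\SL_n(\BR)$, and have dimension greater than $n$ in degrees at least two. Our span is non-zero, has dimension at most $n$, and contains no non-zero constant. So it is the space of linear forms. This means that $d=n$, that $P$ is some $T\in\GL_n(\BR)$, and that $T\Gamma T^{-1}\subseteq\Lambda$.

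Conversely, let $\ell\in\Lambda$ and put $g=T^{-1}\ell T$. By ergodicity, there is $\gamma\in\Gamma$ such that $x$ and $\gamma gx$ both lie in $A_0$ for a non-null set of $x$. For these $x$,
$$\theta(\gamma gx)=(T\gamma T^{-1})\ell\,\theta(x)\in\Lambda\theta(x).$$
By \eqref{eq:OE}, $gx\in\Gamma x$ on a non-null set. Since $\Gamma$ is countable, $g$ agrees with one element of $\Gamma$ on a non-null set, and so $g\in\Gamma$.

\smnoind
$(3)\Rightarrow(2)$. Both linear actions are essentially free, so $L^\infty(\BR^n)$ and $L^\infty(\BR^d)$ are Cartan subalgebras. The action of $\Gamma$ is strongly ergodic on a non-atomic space, and hence non-amenable (\cite{CFW}, \cite{Sch}). By \cite[Theorem A]{HV}, the crossed product of a free ergodic non-amenable non-singular action of a hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy. So the isomorphism can be chosen to carry $L^\infty(\BR^n)$ onto $L^\infty(\BR^d)$. By \cite{FM}, the actions are then orbit equivalent.
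\end{prf}

\end{document}
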